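# The image of the period map for Debarre–Voisin fourfolds, EPW sextics and Gushel–Mukai varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue for Debarre–Voisin fourfolds of the Laza–Looijenga theorem on cubic fourfolds. We determine the image of the period map. We show that hyperplane sections of Gr(3,10) with ADE singularities are stable and fill exactly the complement of five Heegner divisors. We identify the ring of invariants of trivectors in ten variables with a ring of meromorphic modular forms. We also prove the conjectured description of the image of the period map for EPW sextics and Gushel–Mukai varieties.

## 1. Introduction

Let $M$ be an even lattice of signature $(2,20)$, and let $\mathbb D_M^\bullet$ be one component of the cone $\{x\in M_{\mathbb C}:(x,x)=0,\ (x,\bar x)>0\}$. Let $\Gamma_M$ be the group of isometries that preserve this component and act trivially on $M^\vee/M$. Put $\mathcal F_M=\Gamma_M\backslash\mathbb P(\mathbb D_M^\bullet)$. The Heegner divisor $\mathcal D_d\subset\mathcal F_M$ is the image of the hyperplanes $v^\perp$ with $v\in M^\vee$ primitive and $v^2=-d/|M^\vee/M|$.

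Laza [La] and Looijenga [Lo] proved that the periods of smooth cubic fourfolds fill the complement of $\mathcal D_2\cup\mathcal D_6$, and that those of cubics with ADE singularities fill the complement of $\mathcal D_2$. We determine the image for two other locally complete families of hyper-Kähler fourfolds.

### EPW sextics and Gushel–Mukai varieties

Let $\mathfrak M^{\rm EPW}$ be the moduli space of Lagrangians in $\bigwedge^3\mathbb C^6$ with no nonzero decomposable vector. Put $\Lambda=U^2\oplus E_8(-1)^2\oplus\langle-2\rangle^2$. O'Grady [O1, Thm. 1.3] proved that the period map is an open embedding of $\mathfrak M^{\rm EPW}$ into $\mathcal F_\Lambda$ that misses four prime divisors: $\mathcal D_4$, $\mathcal D_8$ and the two components of $\mathcal D_2$. It was conjectured that nothing else is missed (see [De]).

**Theorem A.** *The period map is an isomorphism*
$$\mathfrak M^{\rm EPW}\cong\mathcal F_\Lambda\setminus(\mathcal D_2\cup\mathcal D_4\cup\mathcal D_8).$$
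*The same set is the image of the period map for smooth Gushel–Mukai fourfolds, and for smooth Gushel–Mukai sixfolds.*

### Debarre–Voisin fourfolds

Let $V=\mathbb C^{10}$ and $W=\bigwedge^3V^*$. A trivector $\sigma\in W\setminus 0$ defines a hyperplane section $X_\sigma$ of $G={\rm Gr}(3,V)$. It also defines the Debarre–Voisin variety [DV]
$$Y_\sigma=\{V_6\in {\rm Gr}(6,V):\sigma|_{V_6}=0\}.$$
When $X_\sigma$ is smooth, $Y_\sigma$ is a hyper-Kähler fourfold of K3$^{[2]}$ type with a polarization of square 22 and divisibility 2. Its primitive lattice is
$$L=U^2\oplus E_8(-1)^2\oplus K(-1),\qquad K=\begin{pmatrix}2&1\\1&6\end{pmatrix}.$$
Put $I=\mathbb C[W]^{{\rm SL}(V)}$ and $\mathfrak M={\rm Proj}\,I$. Let $\mathfrak M^\circ\subset\mathfrak M$ be the locus where $X_\sigma$ is smooth. Write $\mathcal F,\Gamma,\mathbb D^\bullet$ for the objects attached to $L$, and set
$$\mathcal H=\mathcal D_2\cup\mathcal D_6\cup\mathcal D_8\cup\mathcal D_{10}\cup\mathcal D_{18}.$$

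The period map $\mathfrak M\dashrightarrow\mathcal F$ is birational by O'Grady [O2]. A prime divisor of $\mathcal F$ is called *HLS* if no divisor of $\mathfrak M$ dominates it. The best previous results on the image are these.

- Debarre, Han, O'Grady and Voisin [DHOV] showed that $\mathcal D_2,\mathcal D_6,\mathcal D_{10},\mathcal D_{18}$ are HLS.
- Oberdieck [Ob] showed that $\mathcal D_8$ is HLS and that $\mathcal D_{30}$ is not.
- Song [So, Cor. 6.5] showed that these five are the only HLS divisors *among Heegner divisors*, and that they contain no period of a smooth $Y_\sigma$.
- Meng [Me], building on work of Han, constructed the trivector for the Hilbert square of a general K3 surface of genus 16.

These results do not exclude missing loci that are not Heegner divisors. In particular, they do not decide whether every such fourfold of Picard number one is a Debarre–Voisin fourfold.

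**Theorem B.**

1. *The period map is an isomorphism $\mathfrak M^\circ\cong\mathcal F\setminus(\mathcal H\cup\mathcal D_{22})$. A polarized fourfold of K3$^{[2]}$ type, of square 22 and divisibility 2, is a Debarre–Voisin fourfold if and only if its period is not in $\mathcal H$.*
2. *If $X_\sigma$ has at worst ADE singularities, then $\sigma$ is stable. These $\sigma$ form an open subset $\mathfrak M^{\rm ADE}\subset\mathfrak M$, and the period map extends to an isomorphism*
$$\mathfrak M^{\rm ADE}\cong\mathcal F\setminus\mathcal H.$$
*The singularities of $X_\sigma$ have the type of the root system of $(-2)$-vectors of $L$ orthogonal to its period. In particular, there are exactly five HLS divisors.*
3. *The ring $I$ is the ring of meromorphic modular forms for $\Gamma$ with poles only along $\mathcal H$, with degree $10k$ corresponding to weight $k$. The discriminant of a trivector is the square of a Borcherds product of weight 32.*

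This lets us replace "general" in the genus 16 results of [Ob, Me] by an exact condition. Let $2\delta_S$ be the class of the exceptional divisor of $S^{[2]}$.

**Corollary C.** *Let $(S,h)$ be any polarized K3 surface of genus 16. The pair $(S^{[2]},2h-7\delta_S)$ is a Debarre–Voisin fourfold with its Plücker polarization if and only if $S$ has no divisor class $D$ in this table.*

| $D^2$ | $-2$ | $0$ | $2$ | $4$ | $6$ |
|---|---|---|---|---|---|
| $D\cdot h$ | $1,2,3$ | $1,\dots,7$ | $8,9,10$ | $11,12,13$ | $14$ |

**Method.** Laza and Looijenga rely on a classification of semistable cubics. We use no such classification, and we do not describe $\mathfrak M\setminus\mathfrak M^{\rm ADE}$. Theorems A and B(1) come from a count in the Picard group, which rests on [BLMM] and [B2]. For B(2), we show that the Hodge norm is the Fourier transform of the invariant measure on the cone over $G$, and that its continuity forces ADE singularities.

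Describing invariants by meromorphic modular forms is Looijenga's idea. Laza and O'Grady [LO] used Picard groups and Borcherds products to compare GIT and Baily–Borel models. Park [Pa] relates singularities, stability and periods for hypersurfaces in projective space by other methods.

## 2. Counting missing divisors

**Proposition 2.1.** *Suppose $M$ contains $U^2$. Let $s$ be the number of classes $\gamma\in M^\vee/M$, up to sign, with $\gamma^2\notin2\mathbb Z$. Let $\mathcal U\subset\mathcal F_M$ be a nonempty affine open subset whose invertible regular functions are constant. Then $\mathcal F_M\setminus\mathcal U$ is a union of at most $s+1$ prime divisors.*

*Proof.* The variety $\mathcal F_M$ is normal and $\mathbb Q$-factorial. Let $\lambda\in{\rm Pic}(\mathcal F_M)_{\mathbb Q}$ be the Hodge class. For $m>0$ with $m\equiv-\gamma^2/2 \pmod{\mathbb Z}$, let $Z(m,\gamma)=Z(m,-\gamma)$ be the Heegner class defined by the vectors $v\in\gamma+M$ with $v^2=-2m$. We use two theorems.

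- The classes $Z(m,\gamma)$ span ${\rm Pic}(\mathcal F_M)_{\mathbb Q}$. This is due to Bergeron, Li, Millson and Moeglin [BLMM]; see [BBFW, §2] for this formulation.
- For every linear form $\ell$ on ${\rm Pic}(\mathcal F_M)_{\mathbb Q}$, the series
$$-\ell(\lambda)\,\mathfrak e_0+\sum_{m,\gamma}\ell(Z(m,\gamma))\,q^m\mathfrak e_\gamma$$
is a holomorphic modular form of weight 11 for a representation of ${\rm SL}_2(\mathbb Z)$ with finite image [B2, McG].

At most $s$ of the classes $Z(m,\gamma)$ have $m<1$. Suppose $\ell$ kills these classes and $\lambda$. Then its series is $O(q)$. Dividing by $q\prod(1-q^n)^{24}$ gives a holomorphic modular form of weight $-1$, which must vanish. Hence $\ell=0$, and
$$\dim{\rm Pic}(\mathcal F_M)_{\mathbb Q}\le s+1.$$

The complement of an affine open subset has pure codimension one. A relation between the classes of its components would give a nonconstant unit on $\mathcal U$. So these classes are linearly independent. ∎

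**Proof of Theorem A.** The Lagrangians containing a decomposable vector form a prime divisor $\Sigma$ in the Lagrangian Grassmannian [O1, §1], which has Picard number one. The complement of $\Sigma$ is therefore affine with only constant units. The same holds for its quotient $\mathfrak M^{\rm EPW}$.

For $\Lambda$ we have $s=3$. By Proposition 2.1, the complement of the image of O'Grady's open embedding is a union of at most four prime divisors. Four are already known, so there is nothing else.

The period maps of Gushel–Mukai fourfolds and sixfolds are the composites of surjections onto $\mathfrak M^{\rm EPW}$ with the EPW period map [DK, De]. This gives the second assertion. ∎

## 3. Periods of trivectors

Put $E=\bigwedge^3V$, and let $C\subset E\setminus0$ be the cone over $G$. A splitting $V=V_3\oplus V_7$ gives a chart $z\in{\rm Hom}(V_3,V_7)=\mathbb C^{21}$ on $G$. Over this chart, the points of $C$ are $r\,x(z)$, where $r\in\mathbb C^*$ and
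$$x(z)=(1,\ z,\ \text{terms of degree 2 and 3 in }z).$$
The local equation of $X_\sigma$ is $f_\sigma(z)=\sigma(x(z))$. Since $K_G=\mathcal O(-10)$, the form $r^9dr\wedge dz$ extends to an ${\rm SL}(V)$-invariant volume form on $C$. Likewise $\eta_\sigma=dz/f_\sigma^{10}$ extends to a volume form on $G\setminus X_\sigma$.

We use the following known facts.

**(P1)** The set $\Delta\subset W$ where $X_\sigma$ is singular is an irreducible hypersurface of degree 640. Its general member has one singular point, a node [DV, Prop. 3.1]. The degree is due to Lascoux. Put $W^\circ=W\setminus\Delta$.

**(P2)** $Y_\sigma$ is a smooth fourfold exactly when $\sigma\in W^\circ$. The incidence correspondence is then a Hodge isometry, up to the sign of the form, from $H^{20}(X_\sigma,\mathbb Z)_{\rm van}$ to $H^2(Y_\sigma,\mathbb Z)_{\rm prim}\cong L$ [BS, Thm. 1.1].

**(P3)** The period map is birational [O2], and $\Delta$ dominates the irreducible divisor $\mathcal D_{22}$ ([DV, §3], [BS]).

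**(P4)** For $\sigma\in W^\circ$, the class $\omega_\sigma={\rm Res}\,\eta_\sigma$ spans $H^{11,9}(X_\sigma)$. Differentiating $\omega_\sigma$ gives an isomorphism
$$W/(\mathbb C\sigma+\mathfrak{sl}(V)\sigma)\cong H^{10,10}(X_\sigma)_{\rm van}\cong\mathbb C^{20}.$$

Fact (P4) is Griffiths' residue calculus, as in [DV, proof of Thm. 2.2]. It needs $H^q(G,\Omega^p(t))=0$ for $q,t>0$ and $p+q\ge20$. Full Bott vanishing fails on $G$, so we check this range.

By Snow [Sn], nonvanishing requires a partition $(a,b,c)$ of $p$ with $a\le7$, no hook of length $t$, and exactly $q$ longer hooks. For $q>0$ there are three possibilities:

- $t=a+1-b$, $\ 2b<a$, $\ q=b$;
- $(a,b,c)=(c+2t-2,\,c+t-1,\,c)$, $\ c<t$, $\ q=b+c$;
- $t=a+2-c$, $\ b+c\le a$, $\ q=c$.

Each gives $p+q\le18$, as required.

We regard $\omega$ as a multivalued map $W^\circ\to\mathbb D^\bullet$ with monodromy in $\Gamma$. It is ${\rm SL}(V)$-invariant and homogeneous of degree $-10$. By (P4) it is a submersion, and all points of $W^\circ$ have finite stabilizer. They are therefore stable, since $W^\circ$ is the nonvanishing locus of an invariant. Thus $\mathfrak M^\circ\to\mathcal F$ is quasi-finite and birational. By Zariski's main theorem it is an open embedding.

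**Lemma 3.1.** *Suppose $X_{\sigma_0}$ has only ADE singularities, and let $B$ be a small ball around $\sigma_0$. The vanishing cycles form a root system $R_0\subset L$ of the corresponding type, and the monodromy group on $B\setminus\Delta$ is its Weyl group. On the finite normal cover $\widetilde B\to B$ that kills this monodromy, $\omega$ extends to a holomorphic map $\widetilde B\to\mathbb D^\bullet$.*

*Proof.* The first assertions are Picard–Lefschetz theory. The Milnor lattices are definite root lattices, so they embed in $L$. The family is topologically trivial outside the Milnor balls. Since $\mathcal O(1)$ is very ample, $B$ contains Morsifications of all the singular points.

For the extension, first suppose that $X_{\sigma_0}$ has a single node, with vanishing cycle $\delta$. The critical value $t$ of $f_\sigma$ near the node is a coordinate on $B$, and $\Delta=\{t=0\}$. Write $\omega=\omega'+b\delta$ with $\omega'\perp\delta$. Cycles orthogonal to $\delta$ can be moved off the Milnor ball, so $\omega'$ is holomorphic on $B$.

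By the Morse lemma, the integral of $dz/df_\sigma$ over the vanishing cycle in $\{f_\sigma=c\}$ is $(c-t)^{19/2}$ times a unit. Up to a constant, $b$ is its ninth derivative in $c$ at $c=0$. So $b$ is $t^{1/2}$ times a unit. The relation $(\omega,\omega)=0$ gives $(\omega',\omega')=2b^2$, which vanishes only to first order. Hence $\omega'(\sigma_0)\neq0$. The limit lies in $\mathbb D^\bullet$ by Griffiths' removable singularity theorem on the double cover.

In general, $\omega$ is now defined on $\widetilde B$ outside codimension two. The domain $\mathbb P(\mathbb D^\bullet)$ is a bounded convex domain. So $[\omega]$ extends into it, by Riemann's extension theorem and the maximum principle. Then $\omega$ is a section of the pulled-back tautological line bundle with no zeros outside codimension two. It therefore extends without zeros. ∎

By equivariance, points over $\Delta$ map into the mirrors $\delta^\perp$ with $\delta\in R_0$. The unique point over $\sigma_0$ maps into their intersection.

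A modular form of weight $k$ is a $\Gamma$-invariant holomorphic function $\phi$ on $\mathbb D^\bullet$, homogeneous of degree $-k$. By Lemma 3.1 and Hartogs' theorem, $\phi\circ\omega$ extends to an element of $I_{10k}$. We obtain a morphism $\pi$ from $W$ to the spectrum of the ring of modular forms. By Baily–Borel, this spectrum contains $\widehat{\mathcal F}=\Gamma\backslash\mathbb D^\bullet$ as an open subset. Define
$$W^\natural=\pi^{-1}(\widehat{\mathcal F}).$$
This open set is a union of fibres of $W\to{\rm Spec}\,I$. By Lemma 3.1, it contains every $\sigma$ for which $X_\sigma$ has at worst ADE singularities.

## 4. The discriminant and the ring of invariants

In the standard model of $E_8$, the vectors
$$a=(1,-1,0,0^5),\qquad b=(2,1,1,0^5)$$
span a primitive copy of $K$. This embeds $L$ in $II_{2,26}=U^2\oplus E_8(-1)^3$. A vector orthogonal to $a$ and $b$ has its first three coordinates proportional to $(1,1,-3)$. So the roots orthogonal to $L$ are the 40 roots of $D_5$ in the last five coordinates.

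Borcherds' form $\Phi_{12}$ for $II_{2,26}$ has weight 12 and vanishes simply, exactly on the mirrors of roots [B1]. Divide it by the 20 linear forms given by the positive roots of $D_5$, and restrict to $\mathbb D^\bullet$. This *quasi-pullback* $\Psi$ is a nonzero modular form of weight 32 and character $\det$ for $\Gamma$. Its zeros are the hyperplanes $v^\perp$, where $v\in L^\vee$ is the projection of a root of $II_{2,26}$ and $v^2<0$ ([BKPS], [GHS, §8]).

**Proposition 4.1.** *The zero set of $\Psi$ is $\mathcal H\cup\mathcal D_{22}$, and $\Psi^2\circ\omega$ is a reduced equation of $\Delta$.*

*Proof.* A vector of $K^\vee$ with pairings $(p,q)$ against $a,b$ has square $2e/11$, where $e=3p^2-pq+q^2$. This number is a square modulo 11. Hence the vectors $v\in L^\vee$ with $-2\le v^2<0$ satisfy
$$v^2=-2e/11,\qquad e\in\{1,3,4,5,9,11\}.$$
Their hyperplanes make up $\mathcal H\cup\mathcal D_{22}$, and they include all the zeros of $\Psi$.

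Conversely, these six values of $e$ are attained, in order, by the projections of the roots
$$\epsilon_3+\epsilon_4,\quad\epsilon_2-\epsilon_3,\quad(\tfrac12,\dots,\tfrac12),\quad\epsilon_1+\epsilon_4,\quad\epsilon_1+\epsilon_2,\quad a.$$
Given $v$, choose the root $\alpha$ in this list whose projection $v'$ has the same square. In $L^\vee/L\cong\mathbb Z/11$, the square determines the class up to sign. After changing the sign of $\alpha$ if necessary, $v-v'\in L$. Then $\alpha+v-v'$ is a root projecting to $v$. This proves the first claim.

The polynomial $\Psi^2\circ\omega$ is nonzero and has degree $10\cdot64=640$. It vanishes on $\Delta$, because nodal periods lie on mirrors. The second claim follows from (P1). ∎

**Proof of Theorem B(1).** By (P1), $\mathfrak M^\circ$ is affine with only constant units. By Proposition 4.1, its open image in $\mathcal F$ misses the six divisors $\mathcal D_{2e}$ above. They are nonempty because $L\supset U$, and they have no common components. For $L$ we have $s=5$, so Proposition 2.1 shows that they form the whole complement.

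The period map for all polarized fourfolds of this type is injective by the Torelli theorem of Verbitsky and Markman [Ma]. Its image misses $\mathcal D_{22}$ [DM, Thm. 6.1]. This gives the second assertion. ∎

**Proof of Theorem B(3).** Let $\phi$ have weight $k$ and poles only along $\mathcal H$. Then $\phi\circ\omega$ is holomorphic on $W^\circ$. By (P3) it is also holomorphic at the general point of $\Delta$. So it lies in $I_{10k}$.

Conversely, the centre of ${\rm SL}(V)$ forces all degrees in $I$ to be multiples of 10. Since $-1\notin\Gamma$, there are nonzero meromorphic modular forms of every weight. By birationality, each $g\in I_{10k}$ is therefore $\phi\circ\omega$ for a meromorphic form $\phi$ of weight $k$. By B(1), the poles of $\phi$ lie in $\mathcal H\cup\mathcal D_{22}$. A pole along $\mathcal D_{22}$ would give $g$ a pole along $\Delta$, by (P3). The statement on the discriminant is Proposition 4.1. ∎

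Let $\widehat{\mathcal H}\subset\widehat{\mathcal F}$ be the cone over $\mathcal H$. It is locally the zero set of one function, so its preimage in $W^\natural$ is empty or has pure codimension one. That preimage misses $W^\circ$ and the general point of $\Delta$, so it is empty.

By B(3), all elements of $I$ are regular functions on $\widehat{\mathcal F}\setminus\widehat{\mathcal H}$. They define an inverse to the map induced by $\pi$. Thus
$$W^\natural/\!/{\rm SL}(V)\ \cong\ \widehat{\mathcal F}\setminus\widehat{\mathcal H}.\tag{4.1}$$
It remains to identify $W^\natural$ and to prove that its points are stable.

## 5. Points of $W^\natural$ have ADE singularities

In this section, $dr$, $dz$ and similar symbols denote Lebesgue measures. Put $\mathbf e(t)=\exp(2\pi i\,{\rm Re}\,t)$.

The invariant volume form on $C$ gives the measure $d\mu=|r|^{18}dr\,dz$. It is homogeneous of degree 20, hence tempered on $E$. Its Fourier transform
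$$u(\sigma)=\int_C\mathbf e(\sigma(x))\,d\mu(x)$$
is an ${\rm SL}(V)$-invariant tempered distribution on $W$. It satisfies $u(t\sigma)=|t|^{-20}u(\sigma)$.

**Lemma 5.1.** *There is a constant $c$ such that $u=c\,(\omega,\bar\omega)$ on $W^\circ$.*

*Proof.* Fix a Hermitian metric on $V$, and let $|\sigma|$ be the pointwise norm of $\sigma$ on $G$. Locally write $x=r\hat x$, with $\hat x$ a smooth section of unit length. Then $d\mu=|r|^{18}dr\,d\nu$ for a smooth volume form $\nu$ on $G$. The form $\eta_\sigma\wedge\bar\eta_\sigma$ is a constant multiple of $|\sigma|^{-20}\nu$.

Insert the factor $\exp(-\pi\|x\|^2/T^2)$ and integrate over $r$. This expresses $u$ as the limit, for $T\to\infty$, of
$$\int_G k_T(\sigma(\hat x))\,d\nu,\qquad k_T(t)=(-\pi^{-2}\partial_t\bar\partial_t)^9\big(T^2e^{-\pi T^2|t|^2}\big).$$
Only a neighbourhood of $X_\sigma$ contributes to the limit. For $\sigma\in W^\circ$, the local function $t=\sigma(\hat x)$ is a submersion there. Using a partition of unity, push $\nu$ forward by $t$ and add the results, to get a smooth density $b(t)$.

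Locally uniformly in $\sigma$, the limit is a constant times $(\partial_t\bar\partial_t)^9b(0)$. By Taylor expansion of $b$, this is a constant times
$${\rm Res}_{s=0}\int_G|\sigma|^{2s}\,\eta_\sigma\wedge\bar\eta_\sigma.$$

Now consider forms that are locally smooth forms divided by powers of $f_\sigma$. For closed 21-forms $\alpha,\beta$ of this kind, the integral $\int|\sigma|^{2s}\alpha\wedge\bar\beta$ continues meromorphically in $s$. Taylor expansion shows that its poles are at most simple. Let $[\alpha,\beta]$ be its residue at $s=0$.

If $\alpha=d\alpha'$, Stokes' theorem turns the integral into
$$-s\int_G|\sigma|^{2s}\,d\log|\sigma|^2\wedge\alpha'\wedge\bar\beta.$$
This last integral also has at most a simple pole at $0$, so $[d\alpha',\beta]=0$. The same holds in the second variable.

By Leray's reduction of poles, $\eta_\sigma$ differs by such an exact form from a closed form that is locally $(df_\sigma/f_\sigma)\wedge\xi+\xi'$. Here $\xi,\xi'$ are smooth and $\xi|_{X_\sigma}$ represents $\omega_\sigma$. For this form, only the term containing $|df_\sigma/f_\sigma|^2$ produces a pole. Its residue is a universal constant times $\int_{X_\sigma}\xi\wedge\bar\xi$. ∎

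**Lemma 5.2.** *The distribution $u$ is a continuous function on $W^\natural$.*

*Proof.* Let $Z\subset\Delta$ be the closed set where $X_\sigma$ has a singularity other than a node. It has codimension at least two in $W$.

*Step 1: $u$ is continuous off $Z$.* A dyadic partition of unity writes $u$ as a smooth function plus
$$\sum_{j\ge0}2^{20j}\int_C\psi(x)\,\mathbf e(2^j\sigma(x))\,d\mu,\qquad\psi\in C_c^\infty(E\setminus0).$$
The phase ${\rm Re}(rf_\sigma(z))$ has critical points only over the singular points of $X_\sigma$. Near a node, its Hessian in the 42 real variables $z$ is nondegenerate. By stationary phase, the integral is $O(2^{-21j})$, locally uniformly for $\sigma\notin Z$. So the series converges locally uniformly.

*Step 2: differential equations.* The function $c(x,\bar x)$ on $\widehat{\mathcal F}$ pulls back to a continuous function $u_0$ on $W^\natural$. By Step 1 and Lemma 5.1, $\theta=u-u_0$ is supported on $Z$.

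Each Plücker quadric $Q$ on $E$ gives a second-order holomorphic differential operator $Q(\partial)$ on $W$. Since $Q\mu=0$, we have $Q(\partial)u=0$. Hence $Q(\partial)u_0=0$ off $Z$.

This equation extends across $Z$. Indeed, $u_0$ is locally bounded, a cutoff at distance $\varepsilon$ from $Z$ has second derivatives $O(\varepsilon^{-2})$, and the $\varepsilon$-neighbourhood of $Z$ locally has volume $O(\varepsilon^4)$. Thus $Q(\partial)\theta=0$ on $W^\natural$.

*Step 3: $\theta=0$.* Suppose not, and let $Z_1\subset Z$ be a component of the Zariski closure of ${\rm supp}\,\theta$. It is ${\rm GL}(V)$-invariant. Take a point $\sigma\in{\rm supp}\,\theta$ that is smooth on $Z_1$ and lies on no other component. Such points are Zariski dense in $Z_1$.

In local coordinates $(y,n)$ with $Z_1=\{n=0\}$, write $\theta$ as a finite sum
$$\theta=\sum\theta_{\alpha\beta}(y)\,\partial_n^\alpha\bar\partial_n^\beta\delta_0(n),$$
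where $\delta_0$ is the Dirac distribution. Let $m$ be the largest value of $|\alpha|+|\beta|$ for which some $\theta_{\alpha\beta}$ has nonzero germ at $\sigma$. The terms of order $m+2$ in $Q(\partial)\theta=0$ give
$$Q|_{N_y^*Z_1}(\xi)\cdot\sum_{|\alpha|+|\beta|=m}\theta_{\alpha\beta}(y)\,\xi^\alpha\bar\xi^\beta=0.$$
If $Q|_{N^*_\sigma Z_1}\neq0$, multiplication by the first factor is an injective map of vector bundles near $\sigma$. This contradicts the choice of $m$. So all Plücker quadrics vanish on $N_\sigma^*Z_1$. By density, this holds at every smooth point of $Z_1$.

Thus every nonzero conormal vector $x$ at $\sigma$ lies in $C$. By invariance of $Z_1$, the vector $x$ kills $\mathfrak{gl}(V)\sigma$. Equivalently, $\sigma$ kills $\mathfrak{gl}(V)x=T_xC$. The conormal bundle of $Z_1$, minus its zero section, therefore lies in
$$\{(\sigma,x):x\in C,\ \sigma|_{T_xC}=0\}.$$
Both sets have dimension 120. The second is irreducible and projects onto $\Delta$. Hence $Z_1=\Delta$, a contradiction. ∎

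We use the classification of plane curve singularities in the following form (see [BHPV, II.8]). A singular germ $g(y_1,y_2)$, possibly nonreduced or zero, fails to be ADE if and only if, in suitable coordinates, it lies in one of the ideals
$$(y_1^2),\qquad(y_1,y_2)^4,\qquad(y_1,y_2^2)^3.\tag{5.1}$$

**Lemma 5.3.** *If $u$ is continuous near $\sigma\neq0$, then $X_\sigma$ has at worst ADE singularities.*

*Proof.* Let $A_T\in{\rm GL}(E)$ be diagonal in a fixed basis, with entries between $T^{-1}$ and $T^{-1/2}$. Let $\psi\in C_c^\infty(E)$ satisfy $\psi(0)=0$. We claim that
$$\int_C\psi(A_Tx)\,\mathbf e(\sigma(x))\,d\mu\longrightarrow0\qquad(T\to\infty),\tag{5.2}$$
uniformly for $\psi$ in bounded sets of test functions.

Indeed, the integral is the pairing of $u$ with the inverse Fourier transform of $\psi\circ A_T$, translated to $\sigma$. This kernel has bounded $L^1$ norm and integral $\psi(0)=0$. Outside any neighbourhood of $\sigma$, it tends to zero in every Schwartz seminorm. Continuity of $u$ near $\sigma$ gives (5.2).

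Centre the chart at a singular point of $X_\sigma$. Put $f=f_\sigma$, and let $k$ be the corank of its Hessian.

*Case $k\ge3$.* We use a scaling argument modelled on Knapp's example in Fourier restriction theory. Diagonalize the Hessian by a linear change of $z$. Give weight $w_i=1/3$ to the $k$ kernel variables and $w_i=1/2$ to the others. Then $Tf(T^{-w}z)$ converges to a polynomial $f_0$ with $f_0(0)=0$.

On $C$, the linear coordinates of $E$ are $r$, the $rz_i$, and others of the form $r\cdot O(|z|^2)$. Let $A_T$ multiply these by $T^{-1}$, $T^{w_i-1}$ and $T^{-1}$ respectively. Choose $\psi\ge0$ supported near $(1,0,0)$ and positive at that point. Substitute $r\mapsto Tr$ and $z\mapsto T^{-w}z$. The integral in (5.2) becomes
$$T^{20-2\sum w_i}\Big(\int\psi(r,rz,0)\,\mathbf e(rf_0(z))\,|r|^{18}dr\,dz+o(1)\Big).$$
If the support of $\psi$ is small, the inner integral has positive real part. The exponent equals $(k-3)/3\ge0$. This contradicts (5.2).

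*Case $k\le2$.* In local holomorphic coordinates,
$$f=g(y_1,y_2)+v_1^2+\dots+v_{19}^2.$$
Choose nonnegative cutoffs $\beta(y)$ and $\gamma(v)$ equal to 1 near $0$. Every test function on $C$ extends to one on $E\setminus0$. So (5.2) with $A_T=T^{-1}$ gives
$$\int\alpha(r)\beta(y)\gamma(v)\,\mathbf e(Trf)\,dr\,dy\,dv=o(T^{-20}),$$
uniformly for $\alpha$ in bounded subsets of $C_c^\infty(\mathbb C^*)$.

Since $\gamma=1$ near $0$, the $v$-integral equals $(2T|r|)^{-19}+O(T^{-N})$ for every $N$. Put $J(r)=\int\beta(y)\,\mathbf e(rg(y))\,dy$. Absorbing $|r|^{-19}$ into $\alpha$ and rescaling $r$, we get
$$\int\alpha(r/T)\,J(r)\,dr=o(T),\tag{5.3}$$
with the same uniformity.

Choose $\chi\in C_c^\infty(\mathbb C)$ with $\hat\chi\ge0$ and $\hat\chi(0)>0$. Split $\chi(r/T)$ into a piece near $0$ and dyadic pieces on $|r|\asymp2^j$, where $1\le2^j\le O(T)$. After rescaling, the dyadic pieces form a bounded family. By (5.3),
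$$T^2\int\hat\chi(Tg(y))\,\beta(y)\,dy=\int\chi(r/T)J(r)\,dr=O(1)+\sum_jo(2^j)=o(T).$$
Hence, in a fixed neighbourhood of $0$, the set $\{|g|\le\varepsilon\}$ has volume $o(\varepsilon)$.

If $g$ were not ADE, it would lie in one of the ideals (5.1). Then $|g|=O(\varepsilon)$ on a polydisc with radii proportional to $(\varepsilon^{1/2},1)$, $(\varepsilon^{1/4},\varepsilon^{1/4})$ or $(\varepsilon^{1/3},\varepsilon^{1/6})$, respectively. Each has volume proportional to $\varepsilon$, a contradiction. ∎

Lemmas 3.1, 5.2 and 5.3 show that
$$W^\natural=\{\sigma\neq 0: X_\sigma\text{ has at worst ADE singularities}\}.\tag{5.4}$$

## 6. Proof of Theorem B(2)

**Lemma 6.1.** *No nontrivial one-parameter subgroup $\rho:\mathbb C^*\to{\rm SL}(V)$ fixes a point $\sigma\in W^\natural$.*

*Proof.* Suppose $\rho$ fixes $\sigma$. The singular points of $X_\sigma$ are isolated, so $\rho$ fixes them. Centre a $\rho$-invariant chart at one of them. Let $w_i$ be the weights of the $z_i$, and let $-d$ be the weight of $r$. Invariance of $rf_\sigma$ and of $r^9dr\wedge dz$ shows that $f_\sigma$ has weight $d$ and that $\sum w_i=10d$.

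We claim that $d=0$. Suppose $d\ne0$, and let $k\le2$ be the corank of the Hessian. The weights on its nondegenerate part add up to $(21-k)d/2$. So the weights on its kernel add up to $(k-1)d/2$. The equivariant splitting lemma gives a residual germ $g$ of weight $d$ on the kernel.

- If $k=0$, we get $0=-d/2$, which is false.
- If $k=1$, the kernel variable has weight $0$. Then $g=0$, and the singularity is not isolated.
- If $k=2$, then $w_1+w_2=d/2$, and $g$ contains a cubic monomial because it is ADE. Up to symmetry this is $y_1^2y_2$ or $y_1^3$. In the first case $w_2=0$, so $g\in(y_1^2)$. In the second case $(w_1,w_2)=(d/3,d/6)$, so $g\in(y_1,y_2^2)^3$. Neither germ is ADE.

This proves the claim. So $X_\sigma$ has no singular point on the components of $G^\rho$ where $\rho$ acts nontrivially on $\mathcal O(1)$. By openness, the same holds for a general $\sigma'\in W^\rho$.

On the remaining components of $G^\rho$, the linear system $W^\rho$ has no base points. By Bertini's theorem, $X_{\sigma'}$ has no singular point there either. The singular locus of $X_{\sigma'}$ is projective and $\rho$-invariant, and it has no fixed point. So it is empty. Then $\sigma'\in W^\circ$ has infinite stabilizer, contrary to (P4). ∎

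Each fibre of $W^\natural\to{\rm Spec}\,I$ contains a closed orbit. Its stabilizer is reductive by Matsushima's theorem, hence finite by Lemma 6.1. This orbit has maximal dimension, so it is the whole fibre. Thus all points of $W^\natural$ are stable. Dividing (4.1) by scalars and using (5.4), we obtain
$$\mathfrak M^{\rm ADE}\cong\mathcal F\setminus\mathcal H.$$
The complement of $\mathfrak M^{\rm ADE}$ has codimension at least two by (P1). So the HLS divisors are exactly the five components of $\mathcal H$.

It remains to identify the singularities. Use the notation of Lemma 3.1, and let $x\in\mathbb D^\bullet$ be the period of $\sigma_0$. We know that $R_0\perp x$. By stability and (4.1), the fibres of $\widetilde B\to\mathbb D^\bullet$ have dimension $99=120-21$, so this map is open.

Let $\delta$ be any root orthogonal to $x$. All points of $\delta^\perp$ near $x$ come from $\widetilde B$. By Proposition 4.1 they come from points over $\Delta$, so they lie on mirrors of $R_0$. There are finitely many such mirrors, so $\delta^\perp$ is one of them and $\delta\in R_0$. ∎

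## 7. Proof of Corollary C

Put $H=2h-7\delta_S$. The sublattice $\mathbb ZH\oplus L$ has index 11 in $H^2(S^{[2]},\mathbb Z)$. So orthogonal projection maps $H^2(S^{[2]},\mathbb Z)$ onto $L^\vee$.

For a divisor class $D$, put $d=D\cdot h$ and $N=d^2-30D^2\ge0$. The projection of $D+b\delta_S$ has square $-2e/11$, where
$$60e=(7d+60b)^2+11N.$$
The period lies in $\mathcal H\cup\mathcal D_{22}$ exactly when $1\le e\le11$ for some $D$ and $b$.

If $N=0$, then $D\in\mathbb Zh$ and $15\mid e$, so this case does not contribute. Otherwise $e\le11$ forces $N$ to be the least positive residue of $d^2$ modulo 60. Replacing $D$ by $\pm D+nh$ preserves $N$ and lets $7d+60b$ range over $\pm7d+30\mathbb Z$. We may therefore take $0\le d\le15$. The least values of $e$ are then as follows.

| $d$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 | 12 | 13 | 14 | 15 |
|---|---|---|---|---|---|---|---|---|---|---|---|---|---|---|---|---|
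| $D^2$ | −2 | 0 | 0 | 0 | 0 | 0 | 0 | 0 | 2 | 2 | 2 | 4 | 4 | 4 | 6 | 6 |
| $e$ | 11 | 1 | 4 | 3 | 3 | 5 | 9 | 11 | 1 | 4 | 9 | 3 | 5 | 9 | 4 | 12 |

Ampleness of $h$ excludes $d=0$. So the period lies in $\mathcal H\cup\mathcal D_{22}$ exactly when $S$ has one of the classes with $D^2\ge0$ listed in Corollary C.

By B(1) and the Torelli theorem, it remains to decide when $H$ is ample. The class $h-t\delta_S$ is ample for small $t>0$. The walls of the ample cone are orthogonal to classes of square $-2$, or of square $-10$ and divisibility 2 (see [DM, §5]). We look for walls with $0<t\le7/2$.

- A class $D-b\delta_S$ of square $-2$ gives such a wall when $D^2=2b^2-2$ and $0<d\le7b$. The Hodge index theorem leaves $D^2=0$ with $1\le d\le7$, and $D^2=6$ with $d=14$.
- A class $2D-b\delta_S$ of square $-10$, with $b$ odd, gives such a wall when $2D^2=b^2-5$ and $0<2d\le7b$. The Hodge index theorem leaves $D^2=-2$ with $1\le d\le3$, and $D^2=2$ with $8\le d\le10$.

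The only new conditions are those with $D^2=-2$. They complete the table. ∎
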